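\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\NaN}{\mathrm{NaN}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Apply}{\mathsf{apply}}
\newcommand{\Split}{\mathsf{split}}
\newcommand{\Compose}{\mathsf{compose}}
\newcommand{\tA}{\widetilde{A}}

\title{Backward stable evaluation of arithmetic expressions in logarithmic time
and stability of parallel Sturm counts and qd transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An arithmetic expression with $n$ operands can be rearranged so that it is
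evaluated in $O(\log n)$ parallel steps. When the expression contains divisions,
the known rearrangements may amplify rounding errors, and Brent asked in 1974
whether this can be avoided. We show that it can, at the price of a constant
factor in time and work. For every expression we construct a program of depth
$O(\log n)$ and size $O(n)$ whose output, at unit roundoff $u$, is a possible
output of serial evaluation at unit roundoff $Cu$. The constant $C$ is absolute,
no extra precision is used, and nothing is assumed about conditioning. All
intermediate values can be recovered at the same cost. As consequences we obtain
logarithmic-time Sturm counts, dqds transforms and tridiagonal solvers that
satisfy the componentwise error bounds of their serial versions, up to a constant
factor.
\end{abstract}

\section{Rounding errors in the parallel evaluation of expressions}
An \emph{arithmetic expression} $E$ is a binary tree whose $n$ leaves hold real
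data $x=(x_1,\dots,x_n)$ and whose internal nodes hold operations from
$\{+,-,\times,\div\}$. The value of a node $\nu$ with children $\nu',\nu''$ and
operation $\circ$ is
\begin{equation}\label{eq:exact}
v_\nu=v_{\nu'}\circ v_{\nu''}.
\end{equation}
Serial evaluation in floating-point arithmetic produces instead
\begin{equation}\label{eq:serial}
v_\nu=(v_{\nu'}\circ v_{\nu''})\exp(\delta_\nu),
\end{equation}
where $|\delta_\nu|$ is at most the unit roundoff $u$. For any real vector
$\delta$ we write $v_\nu(x;\delta)$ for the values defined by \eqref{eq:serial},
and $E(x;\delta)$ for the value at the root. The factors $\exp(\delta_\nu)$ can be
pushed down to the leaves, so serial evaluation is backward stable.

The tree may have depth proportional to $n$. This happens for
\begin{itemize}
\item continued fractions;
\item the pivots of a tridiagonal matrix, whose signs give the Sturm count used
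in bisection;
\item the differential qd transform with shifts (dqds).
\end{itemize}
Brent \cite{Brent74} proved that every expression can nevertheless be evaluated
by $p$ processors in time $4\log_2n+10(n-1)/p$, if the arithmetic is exact; see
also \cite{MullerPreparata,MillerReif}. For expressions without division he
showed that the parallel evaluation is backward stable \cite{Brent73}. With
division his algorithm is not always stable, and \cite{Brent74} closes by asking
whether general expressions can be evaluated stably in this time.

The same difficulty arises in numerical linear algebra. The recurrences above
are compositions of linear fractional maps, so they can be computed by applying
parallel prefix \cite{LadnerFischer} to $2\times2$ matrices. Products of this kind
underlie parallel algorithms for tridiagonal systems \cite{Stone}, for eigenvalues
\cite{Swarztrauber} and for the qd transform \cite{FernandoParlett}, and they have
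recently been used in sequence models \cite{Farsang}. The serial Sturm count is
exact for a matrix with tiny relative changes in its off-diagonal entries
\cite{Kahan}. In contrast, Mathias \cite{Mathias} showed that with parallel prefix
the error in an eigenvalue can be as large as $u$ times the cube of its condition
number; see also \cite{Ren}. Demmel \cite{Demmel93} discusses such examples as
evidence of a trade-off between parallelism and stability. Positive results are
available under diagonal dominance \cite{AmodioMazzia}, for bidiagonal systems
\cite{BarOnLeoncini}, and for methods based on orthogonal transformations
\cite{AmodioBrugnano,BarOnCodenotti}. To our knowledge, no earlier algorithm
evaluates general expressions backward stably in working precision with depth
$O(\log n)$ and size $O(n)$.

Our main result, Theorem \ref{thm:main}, provides such an algorithm. Its output is
exactly $E(x;\delta)$ for some $\delta$ with $|\delta_\nu|\le Cu$, where $C$ does
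not depend on $n$, on the tree or on the data. Hence every error bound that has
been derived from \eqref{eq:serial} holds for the parallel program, with $Cu$ in
place of $u$. The time on $p$ processors is $O(\log n+n/p)$. This answers Brent's
question up to constant factors; our constants are larger than his $4$ and $10$.

In Section \ref{sec:compose} we show that errors in a $2\times2$ matrix are harmless
if they are relatively small in its four entries \emph{and} in its determinant. We
then give a way of storing and multiplying matrices that commits only errors of
this kind. Section \ref{sec:chain} treats long products and Section \ref{sec:expr}
treats general expressions. In Section \ref{sec:tri} the results are applied to
tridiagonal and bidiagonal matrices.

\subsection{Preliminaries}
We use the standard model of rounded arithmetic \cite{Higham} in the form
\[
\fl(s\circ t)=(s\circ t)\exp(\delta),\qquad |\delta|\le u .
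\]
The errors $\delta$ are otherwise arbitrary. Comparisons and changes of sign are
exact, and there is no overflow or underflow. The \emph{size} of a program is its
number of operations, and its \emph{depth} is its number of parallel steps. As in
\cite{Brent74}, the program is prepared from the tree before the data are known.

To avoid excluding any data, we let the values in \eqref{eq:exact} and
\eqref{eq:serial} lie in $\Real\cup\{\infty,\NaN\}$. Here $\infty$ is the unsigned
point at infinity, with the usual rules. The results of $0/0$, $\infty/\infty$,
$0\cdot\infty$, $\infty\pm\infty$ and of every operation involving $\NaN$ are $\NaN$.

Following Olver \cite{Olver}, we measure relative errors logarithmically and write
\[
s\approx_\varepsilon t\quad\text{if}\quad s=t\exp(\theta)\ \text{ for some }|\theta|\le\varepsilon .
\]
This relation is symmetric and preserves signs and zeros. Tolerances add when
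relations are chained, multiplied or divided. For vectors and matrices the
relation is meant entrywise. When the subscript is omitted it is $O(u)$.
\emph{All constants, including those in $O(\cdot)$, are absolute}, and $u$ is assumed
to be smaller than a suitable absolute constant. We never assume that $nu$ is small.

\begin{lem}\label{lem:sum}
Let $|t_1|+|t_2|\le K|t_1+t_2|$ with $K\ge1$, and let $t_i'\approx_\varepsilon t_i$ with
$K\varepsilon\le1/4$. Then $t_1'+t_2'\approx_{2K\varepsilon}t_1+t_2$.
\end{lem}
\begin{proof}
If $t_1+t_2=0$, then all four numbers vanish. Otherwise
$t_1'+t_2'=(t_1+t_2)(1+\eta)$ with
$|\eta|\le K(\exp(\varepsilon)-1)\le1.2K\varepsilon\le0.3$, and
$|\ln(1+\eta)|\le|\eta|/0.7\le2K\varepsilon$.
\end{proof}
If $t_1t_2\ge0$, then of course $t_1'+t_2'\approx_\varepsilon t_1+t_2$.

\subsection{An example}\label{sec:example}
A parallel evaluation forms the dependence of a node on a distant descendant $z$
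before the value of $z$ is known. This dependence is linear fractional, and it
matters how it is stored. Consider
\[
E_1=\alpha+\frac{\beta}{z-\gamma},\qquad
\alpha=3.3333333,\quad\beta=10^{-8},\quad\gamma=1,\quad z=1.0001 .
\]
The relative condition number with respect to the four data is less than $2$.
Serial evaluation in eight-digit decimal arithmetic gives the exact value
$3.3334333$. Multiplying the corresponding $2\times2$ matrices leads to
\begin{equation}\label{eq:matrixform}
E_1=\frac{\alpha z+(\beta-\alpha\gamma)}{z-\gamma},
\end{equation}
which in the same arithmetic gives $(3.3336666-3.3333333)/0.0001=3.333$. Half of the
digits are lost.

One might therefore store all maps in the form $\alpha+\beta/(z-\gamma)$, as cyclic
reduction does. But then the well-conditioned expression $E_2=1/(1+1/z)$ becomes
$1-1/(z+1)$, which at $z=10^{-9}$ evaluates to $0$. We will see in Section
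\ref{sec:profile} that the two failures have a common cause.

\section{Stable composition of $2\times2$ matrices}\label{sec:compose}
\subsection{Perturbations that respect the determinant}\label{sec:profile}
In this section all matrices are real and $2\times2$. They may be singular.

\begin{dfn}
The \emph{profile} of a matrix $M$ is the list of its four entries and its
determinant. We write $M'\simeq_\varepsilon M$ if the two profiles are related by
$\approx_\varepsilon$. A pair of vectors $(z,w)$ is said to \emph{$\varepsilon$-fit} $M$ if
there is a vector $\tilde z$ with $\tilde z\approx_\varepsilon z$ and
$M\tilde z\approx_\varepsilon w$. As before, an omitted tolerance is $O(u)$.
\end{dfn}

Given linear forms $\ell_1,\ell_2,\dots$ on $\Real^2$, let $\mu_{ij}$ be the determinant
with rows $\ell_i,\ell_j$. By Cramer's rule, the values $v_k=\ell_k(z)$ satisfy
\begin{equation}\label{eq:cramer}
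v_k=\frac{\mu_{kj}}{\mu_{ij}}\,v_i+\frac{\mu_{ik}}{\mu_{ij}}\,v_j
\qquad\text{whenever }\mu_{ij}\ne0 .
\end{equation}
With a matrix $M=(m_{ij})$ we associate the four forms given by
$(v_1,v_2,v_3,v_4)=(z,Mz)$. For these,
\begin{equation}\label{eq:minors}
\mu_{12}=1,\quad\mu_{13}=m_{12},\quad\mu_{14}=m_{22},\quad
\mu_{23}=-m_{11},\quad\mu_{24}=-m_{21},\quad\mu_{34}=\det M .
\end{equation}
We call a pair $(i,j)$ \emph{$K$-dominant} for $M$ and $z$ if $\mu_{ij}\neq0$ and
\begin{equation}\label{eq:dominant}
\max\{|\mu_{kj}v_i|,\,|\mu_{ik}v_j|\}\le K\,|\mu_{ij}v_k|\qquad(1\le k\le4).
\end{equation}
The next lemma is a weighted form of the familiar maximum-volume choice of a
basis (see, e.g., \cite{Knuth}).

\begin{lem}\label{lem:dominant}
For every $M$ and $z$ there is a $1$-dominant pair.
\end{lem}
\begin{proof}
Among the pairs with $\mu_{ij}\ne0$, choose one that minimizes $|v_iv_j/\mu_{ij}|$.
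If $v_iv_j=0$, then one term on the right of \eqref{eq:cramer} vanishes and the other
equals $v_k$, so \eqref{eq:dominant} holds. Otherwise minimality gives
$|v_iv_j\mu_{kj}|\le|v_kv_j\mu_{ij}|$, an inequality which is also true when
$\mu_{kj}=0$. Dividing by $|v_j|$ bounds the first term in \eqref{eq:dominant}. The
second is bounded in the same way.
\end{proof}

It follows that an error in the profile can be traded for errors in the input and
the output.

\begin{lem}\label{lem:move}
If $M'\simeq_\varepsilon M$ and $\varepsilon\le1/16$, then for every $z$ the pair $(z,M'z)$
$8\varepsilon$-fits $M$.
\end{lem}
\begin{proof}
Let $v=(z,M'z)$, and let $(i,j)$ be $1$-dominant for $M'$ and $z$. By
\eqref{eq:minors}, the numbers $\mu_{kl}$ belonging to $M$ and to $M'$ are related by
$\approx_\varepsilon$. In particular $\mu_{ij}\ne0$ for $M$ as well, so there is a
$\tilde z$ such that $\tilde v=(\tilde z,M\tilde z)$ has $\tilde v_i=v_i$ and
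$\tilde v_j=v_j$. Express $v_k$ and $\tilde v_k$ by \eqref{eq:cramer}. Corresponding
terms are related by $\approx_{2\varepsilon}$, and each term of $v_k$ has modulus at most
$|v_k|$. Lemma \ref{lem:sum} with $K=2$ gives $\tilde v_k\approx_{8\varepsilon}v_k$.
\end{proof}

\begin{rem}
Both representations in Section \ref{sec:example} fail to respect the profile. The
matrix in \eqref{eq:matrixform} has determinant $-\beta$, and rounding its entries
makes it singular. The parameters $\alpha,\beta,\gamma$ fix the determinant and three
entries to high relative accuracy, but not the fourth entry $\beta-\alpha\gamma$,
which is zero for $E_2$.
\end{rem}

\subsection{Split forms}
We now look for parameters that determine the whole profile to high relative
accuracy. The idea of replacing a matrix by factors that determine the relevant
quantities robustly is well known from eigenvalue computations
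\cite{DemmelKahan,DhillonParlett}.

\begin{dfn}
A \emph{split form} is a triple $R=(a,b,\lambda)$, with columns $a,b\in\Real^2$ and
$\lambda\in\Real$, such that
\begin{equation}\label{eq:tame}
a_1a_2b_1b_2\le0,\qquad
|\lambda a_i|+|b_i|\le2\,|\lambda a_i+b_i|\quad(i=1,2).
\end{equation}
It represents the exact matrix
\[
[R]=(a,\ \lambda a+b)=WU,\qquad W=(a,\ b),\qquad
U=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix}.
\]
\end{dfn}

The first condition in \eqref{eq:tame} rules out cancellation in
$\det[R]=a_1b_2-a_2b_1$. The second limits cancellation in the second column. So by
Lemma \ref{lem:sum} the profile of $[R]$ is computed from $R$ with relative errors
$O(u)$. If a matrix $(a,b)$ has a zero entry, then $(a,b,0)$ is a split form for it.

\begin{lem}\label{lem:robust}
Let $R$ be a split form, and let $W'\approx_\varepsilon W$ and $U'\approx_\varepsilon U$ with
$\varepsilon\le1/16$. Then $\det W'\approx_{2\varepsilon}\det[R]$ and
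$W'U'\simeq_{8\varepsilon}[R]$.
\end{lem}
\begin{proof}
The numbers $a_1b_2$ and $-a_2b_1$ have a nonnegative product, which gives the first
claim. Since $\det U'\approx_{2\varepsilon}1$, we get
$\det(W'U')\approx_{4\varepsilon}\det[R]$. The first column of $W'U'$ is
$\approx_{2\varepsilon}a$. For the second column use Lemma \ref{lem:sum} with $K=2$.
\end{proof}

The routine $w=\Apply(R,z)$ evaluates in floating-point arithmetic
\begin{equation}\label{eq:apply}
t=z_1+\lambda z_2,\qquad w_i=a_it+b_iz_2\quad(i=1,2).
\end{equation}

\begin{lem}\label{lem:apply}
Let $R$ be a split form and $w=\Apply(R,z)$. Then $w=M'z$ for some
$M'\simeq_{16u}[R]$, and $(z,w)$ $128u$-fits $[R]$. If $[R]\simeq M$, then $(z,w)$ fits $M$.
\end{lem}
\begin{proof}
Inserting the rounding errors in \eqref{eq:apply} gives $w=W'U'z$ with
$W'\approx_{2u}W$ and $U'\approx_{2u}U$. Now use Lemmas \ref{lem:robust} and \ref{lem:move}.
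\end{proof}

Every matrix has a split form, and an approximate profile suffices to find one.
The routine $\Split(x,y,\Delta)$ takes two columns $x,y$ and a number $\Delta$. It
evaluates in floating-point arithmetic
\begin{equation}\label{eq:split}
\begin{gathered}
P=x_1y_2,\qquad Q=x_2y_1,\qquad S=P^2+Q^2,\\
\lambda=\frac{y_1y_2(P+Q)}{S},\qquad
b_1=-\frac{y_1Q\Delta}{S},\qquad b_2=\frac{y_2P\Delta}{S},
\end{gathered}
\end{equation}
and returns $(x,b,\lambda)$. In the exceptional case $S=0$ it returns $(x,y,0)$.

\begin{lem}\label{lem:split}
If $(x,y)\approx M$ and $\Delta\approx\det M$, then $R=\Split(x,y,\Delta)$ is a split form
and $[R]\simeq M$.
\end{lem}
\begin{proof}
In this proof $P,Q,S$ are the exact values determined by $x$ and $y$, whereas
$\lambda$ and $b$ are the computed ones. The computed $S$ is $\approx S$. If $S=0$, then
$P=Q=0$, so $m_{11}m_{22}=m_{21}m_{12}=0$. Both $[R]=(x,y)$ and $M$ then have
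determinant zero, and the claim is clear.

Let $S>0$. Since $P\approx m_{11}m_{22}$ and $Q\approx m_{21}m_{12}$, we have
$\Delta=P-Q+O(u)\sqrt S$. The computed values satisfy
\[
\lambda=\frac{y_1y_2\bigl(P+Q+O(u)\sqrt S\bigr)}{S},\qquad
b_1\approx-\frac{y_1Q\Delta}{S},\qquad b_2\approx\frac{y_2P\Delta}{S}.
\]
Thus $x_1b_2\approx P^2\Delta/S$ and $-x_2b_1\approx Q^2\Delta/S$. These two numbers have a
nonnegative product, which is the first condition in \eqref{eq:tame}. Adding them
gives $\det[R]\approx\Delta\approx\det M$. Next, using $|P|,|Q|\le\sqrt S$,
\begin{align*}
\lambda x_1&=y_1\Bigl(\frac{P(P+Q)}{S}+O(u)\Bigr),&
b_1&=y_1\Bigl(\frac{Q(Q-P)}{S}+O(u)\Bigr),\\
\lambda x_2&=y_2\Bigl(\frac{Q(P+Q)}{S}+O(u)\Bigr),&
b_2&=y_2\Bigl(\frac{P(P-Q)}{S}+O(u)\Bigr).
\end{align*}
In each row the two fractions have sum $1$. By the Cauchy--Schwarz inequality and
$(P+Q)^2+(P-Q)^2=2S$, their moduli have sum at most $\sqrt2$. Hence
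\[
\lambda x_i+b_i\approx y_i,\qquad|\lambda x_i|+|b_i|\le(\sqrt2+O(u))\,|y_i| .
\]
This proves $[R]\simeq M$ and, for small $u$, the second condition in \eqref{eq:tame}.
\end{proof}

\subsection{The product of two split forms}
Let $R_A=(a,b,\lambda)$ and $R_B$ be split forms, with $A=[R_A]$ and $B=[R_B]$. The
routine $\Compose(R_B,R_A)$ multiplies $B$ by the two factors of $A$ in turn:
\begin{equation}\label{eq:compose}
\begin{aligned}
\Delta&=\det[R_A]\cdot\det[R_B],\\
x&=\Apply(R_B,a),\qquad y=\Apply(R_B,b),\\
R&=\Split(x,y,\Delta),\\
w&=\Apply\bigl(R,(\lambda,1)^\top\bigr),\\
\Compose(R_B,R_A)&=\Split(x,w,\Delta).
\end{aligned}
\end{equation}
Each determinant in the first line is computed by the formula $a_1b_2-a_2b_1$.

\begin{lem}\label{lem:compose}
The result of \eqref{eq:compose} is a split form. Its matrix $H$ satisfies
$H\simeq B\tA$ for some $\tA\simeq A$. In particular $\det H\approx\det A\det B$. The
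exceptional case $S=0$ can occur in \eqref{eq:compose} only if $\det A\det B=0$.
\end{lem}
\begin{proof}
We have $\Delta\approx\det A\det B$. By Lemma \ref{lem:apply} there are
$\tilde a\approx a$ and $\tilde b\approx b$ with $x\approx B\tilde a$ and $y\approx B\tilde b$.
Put $\widetilde W=(\tilde a,\tilde b)$ and $N=B\widetilde W$. Lemma \ref{lem:robust}
gives $\det\widetilde W\approx\det A$, so $\Delta\approx\det N$. By Lemma \ref{lem:split},
$R$ is a split form with $[R]\simeq N$.

By Lemma \ref{lem:apply} again, $w\approx N(\tilde\lambda,\kappa)^\top$ for some
$\tilde\lambda\approx\lambda$ and $\kappa\approx1$. Set
\[
\tA=\widetilde W\begin{pmatrix}1&\tilde\lambda\\0&\kappa\end{pmatrix}.
\]
Then $\tA\simeq A$ by Lemma \ref{lem:robust}. Moreover $(x,w)\approx B\tA$ and
$\Delta\approx\kappa\det N=\det(B\tA)$, so Lemma \ref{lem:split} applies to the last line
of \eqref{eq:compose}. Finally, $S=0$ forces $\det N=0$ or $\det(B\tA)=0$, as we saw in
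the proof of that lemma.
\end{proof}

\begin{rem}
The only hypothesis of Lemma \ref{lem:compose} is \eqref{eq:tame}, and the computed
result satisfies \eqref{eq:tame} exactly. The lemma can therefore be applied to its
own output any number of times, always with the same constants.
\end{rem}

\subsection{Recovering the intermediate vector}
A pair that fits a product can be divided into pairs that fit the factors. In the
next lemma it is essential that the tolerance of the new fits does not depend on
that of the old one.

\begin{lem}\label{lem:bridge}
There are constants $c,\varepsilon_0>0$ with the following property. Let $A,B,H$ be as in
Lemma \ref{lem:compose}, and let $(z,w)$ $\varepsilon$-fit $H$, where $\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(a)] There are vectors $z',m,w'$ such that $(z',m)$ $cu$-fits $A$, $(m,w')$
$cu$-fits $B$, and $(z',w')\approx_{c(\varepsilon+u)}(z,w)$.
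\item[(b)] Such vectors can be computed from $z$, $w$ and the three split forms with
$O(1)$ floating-point operations and comparisons.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Since $H\simeq B\tA$, the definition of a fit and Lemma \ref{lem:move} give a
vector $\zeta$ with
\begin{equation}\label{eq:zeta}
(\zeta,B\tA\zeta)\approx_{\varepsilon+O(u)}(z,w).
\end{equation}
Take $(z',m,w')=(\zeta,\tA\zeta,B\tA\zeta)$. Then $w'=Bm$, and $(z',m)$ fits $A$ by Lemma
\ref{lem:move}.

(b) Consider the six linear forms
\[
(\ell_1(\xi),\dots,\ell_6(\xi))=(\xi,\ B\tA\xi,\ \tA\xi),\qquad \xi\in\Real^2 .
\]
For indices in $\{1,2,3,4\}$, their determinants $\mu_{kl}$ are the numbers
\eqref{eq:minors} for $B\tA\simeq H$. For indices in $\{1,2,5,6\}$ they are those for
$\tA\simeq A$. For indices in $\{5,6,3,4\}$ they are those for $B$, multiplied by
$\det\tA$. So, although $\tA$ is unknown, we can compute $\hat\mu_{kl}\approx\mu_{kl}$ for
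all $k,l$ from the three split forms. Write $(\hat v_1,\dots,\hat v_4)=(z,w)$ and
$v_k=\ell_k(\zeta)$, with $\zeta$ as in \eqref{eq:zeta}.

\smallskip
\noindent\textbf{Step 1.} Find $i,j\le4$ with $\hat\mu_{ij}\ne0$ that pass the test
\eqref{eq:dominant} with $K=2$, evaluated in floating-point arithmetic on $\hat\mu$ and
$\hat v$. Each side of each inequality in the test is $\approx_{\varepsilon+O(u)}$ its exact
counterpart for $\mu$ and $v$. Hence, for small $\varepsilon_0$ and $u$, a pair that is
$1$-dominant for $B\tA$ and $\zeta$ passes, and such a pair exists by Lemma
\ref{lem:dominant}. For the same reason, every pair that passes is $3$-dominant for
$B\tA$ and $\zeta$.

\smallskip
\noindent\textbf{Step 2.} By \eqref{eq:cramer}, the matrix
\[
M=\frac1{\mu_{ij}}\begin{pmatrix}\mu_{5j}&\mu_{i5}\\\mu_{6j}&\mu_{i6}\end{pmatrix}
\]
maps $(\ell_i,\ell_j)^\top$ to $(\ell_5,\ell_6)^\top$, and therefore
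$\det M=\mu_{56}/\mu_{ij}$. Compute its profile from $\hat\mu$ by these formulas, pass
the result to $\Split$, and call $\Apply$ with the resulting split form and the
vector $(\hat v_i,\hat v_j)^\top$. Let $m$ be the output. By Lemmas \ref{lem:split} and
\ref{lem:apply}, $m\approx M(v_i^*,v_j^*)^\top$ for some $v_i^*\approx\hat v_i$ and
$v_j^*\approx\hat v_j$. Define $\zeta^*$ by $\ell_i(\zeta^*)=v_i^*$ and
$\ell_j(\zeta^*)=v_j^*$, and put $v_k^*=\ell_k(\zeta^*)$ for all $k$. Then
$m\approx\tA\zeta^*$.

\smallskip
\noindent\textbf{Step 3.} Compute $(z',w')=(v_1',\dots,v_4')$ by evaluating
\[
v_k'=(\hat\mu_{kj}\hat v_i+\hat\mu_{ik}\hat v_j)/\hat\mu_{ij}\qquad(1\le k\le4).
\]
Fix $k\le4$, and let $v_k=t_1+t_2$ and $v_k^*=t_1^*+t_2^*$ be the decompositions
\eqref{eq:cramer}. We have $|t_1|+|t_2|\le6|v_k|$ by Step 1, and
$t_l^*\approx_{\varepsilon+O(u)}t_l$. Lemma \ref{lem:sum} gives
\begin{equation}\label{eq:drift}
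v_k^*\approx_{O(\varepsilon+u)}v_k .
\end{equation}
For small $\varepsilon_0$ and $u$ it follows that $|t_1^*|+|t_2^*|\le7|v_k^*|$. The computed
$v_k'$ is a sum of two terms that are $\approx t_1^*$ and $\approx t_2^*$, with tolerances
that do not involve $\varepsilon$. A second use of Lemma \ref{lem:sum} gives
$v_k'\approx v_k^*$.

\smallskip
We have shown that $(z',m,w')\approx(\zeta^*,\tA\zeta^*,B\tA\zeta^*)$. Hence $(m,w')$ fits
$B$, and $(z',m)$ fits $A$ by Lemma \ref{lem:move}. The relation between $(z',w')$ and
$(z,w)$ follows from \eqref{eq:drift} and \eqref{eq:zeta}.
\end{proof}

\section{Error propagation in long products}\label{sec:chain}
In this section we apply a product $G_k\cdots G_1$ to a vector $z$, where each
$G_t=[R_t]$ is given by a split form. In Section \ref{sec:expr} some factors will
become available later than others. To allow for this we give the factors positive
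weights $\omega_1,\dots,\omega_k$ with sum $\Omega$. Equal weights yield depth
$O(1+\log k)$.

\begin{thm}\label{thm:chain}
There is a bracketing of the product, depending only on the weights, in which $R_t$
passes through at most $4(1+\log_2(\Omega/\omega_t))$ of the $k-1$ calls of $\Compose$,
and for which the following holds. Let $R$ be the computed product and
$w=\Apply(R,z)$.
\begin{enumerate}
\item[(a)] There are vectors $z_0=z,z_1,\dots,z_k=w$ such that $(z_{t-1},z_t)$ fits $G_t$
for $1\le t\le k$, with a tolerance $O(u)$ that is independent of $k$.
\item[(b)] Such vectors can be computed with $O(k)$ further operations and
comparisons, in depth $O(1+\max_t\log(\Omega/\omega_t))$.
\end{enumerate}
\end{thm}

With the usual balanced bracketing, the middle of the product would receive an
error at each of about $\log_2k$ levels. We avoid this by removing the two outermost
factors before each subdivision.

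\begin{proof}
\textbf{The bracketing.} We divide intervals of indices, called \emph{blocks}, into
\emph{parts}, starting with the block $[1,k]$. The parts of a block with one or two
indices are these indices. A longer block $[i,j]$ has the parts
\[
i,\qquad[i+1,h-1],\qquad h,\qquad[h+1,j-1],\qquad j,
\]
where $h$ is a weighted median of $[i+1,j-1]$. Each of the two intervals then has at
most half the weight of $[i,j]$. Empty intervals are dropped, and the others are
treated recursively as blocks. We say that a block \emph{owns} the indices listed
individually among its parts. Every index has exactly one owner.

The split form of a block is obtained from those of its parts by at most four calls
of $\Compose$. A block at recursion depth $d$ has weight at most $2^{-d}\Omega$, so
the index $t$ lies in at most $1+\log_2(\Omega/\omega_t)$ blocks. This gives the stated
number of calls.

Let \emph{position} $t$ be the place between $G_t$ and $G_{t+1}$, for $0\le t\le k$. A
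call that forms the product over $[i,j]$ has its \emph{ends} at positions $i-1$ and
$j$. Each end of a call made in a block is adjacent to an index owned by that block.
A position is adjacent to at most two indices. Therefore
\begin{equation}\label{eq:eight}
\text{every position is an end of at most eight calls.}
\end{equation}

\noindent\textbf{The vectors.} The calls form a binary tree with leaves
$R_1,\dots,R_k$. We attach a pair of vectors to each node of this tree, from the
root downwards. The root receives $(z,w)$, which $128u$-fits its matrix by Lemma
\ref{lem:apply}. At each call we use Lemma \ref{lem:bridge}, and pass $(z',m)$ and
$(m,w')$ to the two operands. If the operands meet at position $t$, we set $z_t=m$.
This defines each of $z_1,\dots,z_{k-1}$ exactly once.

Put $c_1=\max\{128,c\}$ and $c_2=c(c_1+1)$, and assume $c_1u\le\varepsilon_0$. By induction,
the pair at every node $c_1u$-fits the matrix of that node. Consequently each call
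changes the vectors at its two ends within tolerance $c_2u$. The pair that reaches
the leaf $R_t$ arises from $z_{t-1}$ and $z_t$ through changes made by calls that have
an end at position $t-1$ and at position $t$, respectively. By \eqref{eq:eight},
$(z_{t-1},z_t)$ therefore $(c_1+8c_2)u$-fits $G_t$.

Using Lemma \ref{lem:bridge}(a) in this construction proves (a). Using Lemma
\ref{lem:bridge}(b), with all nodes of one level treated in parallel, proves (b).
\end{proof}

\section{Stable evaluation of general expressions}\label{sec:expr}
We can now state the main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every expression $E$ with $n\ge2$
leaves, there are two programs of size at most $Cn$ and depth at most $C\log_2n$ with
the following properties. These hold for all real data $x$, all $u\le1/C$ and all
rounding errors.
\begin{enumerate}
\item[(a)] The first program returns $E(x;\delta)$ for some $\delta$ with
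$\max_\nu|\delta_\nu|\le Cu$.
\item[(b)] The only test in the first program is whether $S=0$ in \eqref{eq:split}. If
this case occurs, then $v_\nu(x;\delta)=0$ at some node or leaf $\nu$, for the $\delta$
in (a).
\item[(c)] The second program, which uses comparisons, returns a value $\hat v_\nu$ for
every node. There is a single $\delta$ with $\max_\nu|\delta_\nu|\le Cu$ such that
$\hat v_\nu\approx_{Cu}v_\nu(x;\delta)$ for all $\nu$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:brent}
Every expression can be evaluated by $p$ processors in time $O(\log n+n/p)$ so that
the computed result is the exact value of the expression at data $\tilde x$ with
$\tilde x_j\approx_{Cd_ju}x_j$. Here $d_j<n$ is the depth of the $j$th leaf.
\end{cor}

For serial evaluation the corresponding tolerance is $d_ju$. In both cases, a datum
that occurs at several leaves is perturbed separately at each of them.

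\begin{rem}
Deleting the test $S=0$ turns the first program into a straight-line program over
$+,-,\times,\div$, as considered in \cite{Brent74}. Part (a) holds for every run of this
program that does not divide by zero. By (b), a division by zero is possible only if
some subexpression vanishes in a serial evaluation with unit roundoff $Cu$. The orders
of size and depth are optimal, since a function of $n$ variables needs at least $n-1$
binary operations and $\log_2n$ steps.
\end{rem}

The program is described in Section \ref{sec:program}. Its cost is bounded in Section
\ref{sec:cost} and its error in Section \ref{sec:error}.

\subsection{The program}\label{sec:program}
As in \cite{Brent74}, we carry numerators and denominators. A vector $f\in\Real^2$
stands for $\val f=f_1/f_2\in\Real\cup\{\infty,\NaN\}$, and a leaf holds $(x_j,1)^\top$.
Define
\[
f\pm g=\binom{f_1g_2\pm f_2g_1}{f_2g_2},\qquad
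f\times g=\binom{f_1g_1}{f_2g_2},\qquad
f\div g=\binom{f_1g_2}{f_2g_1};
\]
in this section the four symbols always have this meaning when applied to vectors.
Then $\val(f\circ g)=\val f\circ\val g$ in all cases, and $f\approx_\varepsilon g$ implies
$\val f\approx_{2\varepsilon}\val g$. If one operand $s$ is fixed, the result is linear in the
other operand $f$. The matrices of $f\pm s$, $s-f$, $f\times s$, $f\div s$ and $s\div f$
are
\begin{equation}\label{eq:elementary}
\begin{pmatrix}s_2&\pm s_1\\0&s_2\end{pmatrix},\quad
\begin{pmatrix}-s_2&s_1\\0&s_2\end{pmatrix},\quad
\begin{pmatrix}s_1&0\\0&s_2\end{pmatrix},\quad
\begin{pmatrix}s_2&0\\0&s_1\end{pmatrix},\quad
\begin{pmatrix}0&s_1\\s_2&0\end{pmatrix}.
\end{equation}
Each has a zero entry, so a split form for it is available without rounding.

We use the decomposition of the tree into heavy paths \cite{SleatorTarjan}. Given a
subtree with $N\ge2$ leaves, start at its root and repeatedly move to a child with the
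larger number of leaves, breaking ties arbitrarily. Stop at a node $\nu_0$ whose
children are both leaves. Let $\nu_0,\nu_1,\dots,\nu_k$ be this path, read upwards. For
$t\ge1$, let $\omega_t$ be the number of leaves in the subtree of the child of $\nu_t$
that is off the path. Then $\omega_t\le N/2$ and $\sum_t\omega_t\le N$. The vector for the
given subtree is computed as follows.
\begin{enumerate}
\item Recursively and in parallel, compute the vectors $s^{(1)},\dots,s^{(k)}$ of the
children off the path. Compute the vector $z$ of $\nu_0$ directly from its two leaves,
which takes at most one rounded operation.
\item Let $G_t$ be the matrix \eqref{eq:elementary} for the operation at $\nu_t$ and the
operand $s^{(t)}$.
\item Return the vector $w$ of Theorem \ref{thm:chain}, for the weights $\omega_t$. If
$k=0$, return $w=z$.
\end{enumerate}
Every operation is started as soon as its operands are ready. At the root of $E$, the
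first program ends by dividing $w_1$ by $w_2$.

The second program does the same and then, on all paths simultaneously, computes the
vectors $z_t$ of Theorem \ref{thm:chain}(b). It returns the rounded quotient of the
components of $z_t$ as $\hat v_{\nu_t}$.

\subsection{Size and depth}\label{sec:cost}
The paths partition the $n-1$ internal nodes, and a path with $k+1$ nodes costs
$O(k+1)$ operations. So the size is $O(n)$.

Let $c_0$ bound the depth of four consecutive calls of $\Compose$; it also bounds the
depth of $\Apply$. We claim that the vector of a subtree with $N$ leaves is ready after
$3c_0\log_2N$ steps. This is clear for $N\le2$. For $N>2$, induction and Theorem
\ref{thm:chain} bound the number of steps by
\[
\max_t\Bigl\{3c_0\log_2\omega_t+c_0\Bigl(1+\log_2\frac N{\omega_t}\Bigr)\Bigr\}+c_0
\le3c_0\log_2N,
\]
where we used $\log_2(N/\omega_t)\ge1$. The additional phase of the second program has
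depth $O(\log n)$, because $1\le\omega_t\le\Omega\le n$ on every path.

\subsection{The backward error}\label{sec:error}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider one path, and let $z_0,\dots,z_k$ be the vectors of Theorem \ref{thm:chain}.
For $1\le t\le k$, the pair $(z_{t-1},z_t)$ fits $G_t$. So we may choose a vector
$f_{\nu_{t-1}}$ with
\[
f_{\nu_{t-1}}\approx z_{t-1},\qquad G_tf_{\nu_{t-1}}\approx z_t .
\]
At the top of the path put $f_{\nu_k}=z_k=w$. Do this for every path, and give each
leaf its exact vector.

The child of $\nu_t$ that is off the path is a leaf or the top of another path. Its
vector is therefore exactly the $s^{(t)}$ from which $G_t$ was formed. Also
$f_{\nu_t}\approx z_t\approx G_tf_{\nu_{t-1}}$ for $t\ge1$, and $f_{\nu_0}\approx z$. Hence
\[
f_\nu\approx f_{\nu'}\circ f_{\nu''}
\]
at every internal node of $E$. Applying $\val$, we find that
$\val f_\nu=v_\nu(x;\delta)$ for all $\nu$, with $|\delta_\nu|=O(u)$. The error of the
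final division is absorbed in $\delta$ at the root. This proves (a). If we use the
computed vectors $z_t$, then $\hat v_{\nu_t}\approx\val z_t\approx\val f_{\nu_t}$, which
proves (c).

For (b), suppose that $S=0$ occurs on some path. By repeated use of Lemma
\ref{lem:compose}, one of the matrices $G_t$ of this path is singular. By
\eqref{eq:elementary}, $s^{(t)}$ has a zero component, so the corresponding value
$v_\nu(x;\delta)$ is $0$, $\infty$ or $\NaN$. The last two values can only arise after a
division by a zero value further down.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brent}]
If step $i$ of the program consists of $n_i$ operations, then $p$ processors need
$\sum_i\lceil n_i/p\rceil=O(\log n+n/p)$ steps; this is Brent's scheduling argument
\cite{Brent74}. A positive factor on the value of a sum or difference can be moved to
both operands. A positive factor on a product or quotient can be moved to the first
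operand. Moving all factors $\exp(\delta_\nu)$ down in this way leaves at most $d_j$ of
them on $x_j$.
\end{proof}

\section{Stability of parallel tridiagonal recurrences}\label{sec:tri}
In this section we transfer three classical serial error bounds to programs of depth
$O(\log n)$ and size $O(n)$. Each of them needs all the intermediate values to belong
to one and the same perturbed problem.

\subsection{Sturm counts}
Let $T$ be a symmetric tridiagonal matrix with diagonal $\alpha_1,\dots,\alpha_n$ and
off-diagonal $\beta_1,\dots,\beta_{n-1}$. We may assume that no $\beta_t$ is zero, since
otherwise $T$ splits into blocks. The leading principal minors of $T-\sigma I$ satisfy
\begin{equation}\label{eq:sturm}
\chi_0=1,\qquad\chi_1=\alpha_1-\sigma,\qquad
\chi_t=(\alpha_t-\sigma)\chi_{t-1}-\beta_{t-1}^2\chi_{t-2}.
\end{equation}
The number of eigenvalues of $T$ below $\sigma$ equals the number of sign changes in
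$\chi_0,\dots,\chi_n$ after zeros are deleted \cite{Wilkinson}.

\begin{thm}\label{thm:sturm}
There is a program of size $O(n)$ and depth $O(\log n)$ that, given $T$ and $\sigma$,
returns the exact number of eigenvalues below $\sigma$ of a symmetric tridiagonal
matrix $\widetilde T$. This matrix has the same diagonal as $T$, and its off-diagonal
entries satisfy $\tilde\beta_t\approx_{O(u)}\beta_t$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:chain}(b), with equal weights, to $z=(1,0)^\top$ and
\[
G_t=\begin{pmatrix}\fl(\alpha_t-\sigma)&-\fl(\beta_{t-1}^2)\\1&0\end{pmatrix}
\qquad(1\le t\le n),
\]
where $\beta_0=1$. Choose $f^{(t-1)}\approx z_{t-1}$ with $G_tf^{(t-1)}\approx z_t$, and put
$f^{(n)}=z_n$. Then $f^{(t)}\approx G_tf^{(t-1)}$. Let $\xi_t$ be the first component of
$f^{(t)}$, and let $\xi_{-1}=0$. We have $\xi_0>0$, and the second component of $f^{(t)}$
is $\approx\xi_{t-1}$. Hence there are $\rho_t\approx1$ and $\kappa_t\approx1$ with
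\[
\xi_t=\rho_t\bigl((\alpha_t-\sigma)\xi_{t-1}-\kappa_t\beta_{t-1}^2\xi_{t-2}\bigr)
\qquad(1\le t\le n).
\]
The numbers $\tilde\chi_t=\xi_t/(\xi_0\rho_1\cdots\rho_t)$ therefore satisfy
\eqref{eq:sturm} with $\beta_{t-1}$ replaced by
$\tilde\beta_{t-1}=\beta_{t-1}(\kappa_t/\rho_{t-1})^{1/2}$.

The sign of $\tilde\chi_t$ is that of the first component of the computed vector $z_t$.
If $\tilde\chi_t=0$ with $0<t<n$, then its two neighbours are nonzero and have opposite
signs. So the count for $\widetilde T$ is
\[
\#\{t:\tilde\chi_{t-1}\tilde\chi_t<0\}+\#\{t:0<t<n,\ \tilde\chi_t=0\},
\]
and this is obtained by a parallel sum of integers.
\end{proof}

\begin{rem}
Up to the constant, this is Kahan's bound for the serial count \cite{Kahan}. It
implies that the eigenvalues of $\widetilde T$ and $T$ differ by
$O(u)\max_t|\beta_t|$. The singular values of a bidiagonal matrix of order $n$,
together with their negatives, are the eigenvalues of a tridiagonal matrix with zero
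diagonal whose off-diagonal consists of the bidiagonal entries. Changing these entries
within tolerance $\varepsilon$ changes every singular value within tolerance
$(2n-1)\varepsilon$ \cite{DemmelKahan}. So each parallel count is correct for singular
values that are $\approx_{O(nu)}$ the true ones, however small these may be.
\end{rem}

\subsection{The dqds transform}
The dqds transform \cite{FernandoParlett} with shift $\tau$ maps $q_1,\dots,q_n$ and
$e_1,\dots,e_{n-1}$ to $q',e'$ by
\[
d_1=q_1-\tau,\qquad q_i'=d_i+e_i,\qquad e_i'=\frac{e_iq_{i+1}}{q_i'},\qquad
d_{i+1}=\frac{d_iq_{i+1}}{q_i'}-\tau\qquad(i<n),
\]
and $q_n'=d_n$. In the form
\begin{equation}\label{eq:dqds}
s_i=1+e_i/d_i,\qquad d_{i+1}=q_{i+1}/s_i-\tau,
\end{equation}
each intermediate result is used once, so $d_n$ is an expression with $O(n)$ leaves.
We compute all $\hat d_i$ and $\hat s_i$ by Theorem \ref{thm:main}(c). Then we evaluate
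$\hat q_i'=\hat d_i\hat s_i$ and $\hat e_i'=e_iq_{i+1}/\hat q_i'$ for all $i<n$ in parallel,
and put $\hat q_n'=\hat d_n$.

\begin{thm}
Suppose that $\hat d_i$ and $\hat s_i$ are finite and nonzero for $i<n$. Then there are
arrays $(\tilde q,\tilde e)\approx(q,e)$ whose exact dqds transform
$(\tilde q',\tilde e')$, with the same shift $\tau$, satisfies
$(\tilde q',\tilde e')\approx(\hat q',\hat e')$.
\end{thm}
\begin{proof}
Consider the perturbed evaluation of \eqref{eq:dqds} given by Theorem
\ref{thm:main}(c). Let $\tilde d_i$ be the result of its $i$th subtraction before the
factor $\exp(\delta_\nu)$ is applied, and put $\tilde q_1=q_1$. Absorb this factor, and
that of the division $e_i/d_i$, into $\tilde e_i$. Absorb the factors of the addition
and of the division $q_{i+1}/s_i$ into $\tilde q_{i+1}$. With
$\tilde s_i=1+\tilde e_i/\tilde d_i$, the quantities with tildes satisfy \eqref{eq:dqds}
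exactly, and $\hat d_i\approx\tilde d_i$, $\hat s_i\approx\tilde s_i$. Each output is
formed from these and from the data by at most three multiplications or divisions.
\end{proof}

This is the mixed relative stability that Fernando and Parlett proved for the serial
transform.

\subsection{Tridiagonal systems}
Let $T$ have subdiagonal $\gamma_2,\dots,\gamma_n$, diagonal $\alpha_1,\dots,\alpha_n$ and
superdiagonal $\beta_1,\dots,\beta_{n-1}$. Gaussian elimination without pivoting solves
$Tx=r$ by the recurrences
\[
d_i=\alpha_i-\gamma_i\beta_{i-1}/d_{i-1},\qquad
y_i=r_i-l_iy_{i-1},\qquad
x_i=(y_i-\beta_ix_{i+1})/d_i,
\]
where $l_i=\gamma_i/d_{i-1}$ and terms with indices out of range are omitted. We
evaluate them one after another by Theorem \ref{thm:main}(c), treating the output of
each as data for the following ones. Let $L$ be unit lower bidiagonal with the computed
subdiagonal $l_i$. Let $U$ be upper bidiagonal with the computed diagonal $d_i$ and the
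superdiagonal $\beta_i$.

\begin{cor}
If the computed pivots are finite and nonzero, then the computed solution satisfies
$(T+\Delta T)x=r$ with $|\Delta T|\le O(u)\,|L|\,|U|$ entrywise.
\end{cor}
\begin{proof}
Let each $\theta$ denote a possibly different number of size $O(u)$. By Theorem
\ref{thm:main}(c), the computed quantities satisfy
\begin{align*}
\alpha_i&=d_i(1+\theta)+l_i\beta_{i-1}(1+\theta),&\gamma_i&=l_id_{i-1}(1+\theta),\\
r_i&=y_i(1+\theta)+l_iy_{i-1}(1+\theta),&y_i&=d_ix_i(1+\theta)+\beta_ix_{i+1}(1+\theta).
\end{align*}
The first row gives $|T-LU|\le O(u)|L||U|$. The second gives $L'U'x=r$ with
$L'\approx L$ and $U'\approx U$. Take $\Delta T=L'U'-T$.
\end{proof}

This is again the serial bound \cite{Higham}, up to the constant.

\section{Conclusion}
For arithmetic expressions, logarithmic depth costs only a constant factor in work
and in backward error. The instability of earlier schemes can be removed by changing
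the way in which linear fractional maps are stored. It suffices to keep the four
entries and the determinant relatively accurate, and split forms do this by rational
formulas, with no pivoting.

We have made no attempt to optimize the constants. One call of $\Compose$ takes about
sixty operations, against twelve for an ordinary matrix product, and we do not know
whether stability is compatible with Brent's original constants. Our model ignores
overflow and underflow, so an implementation would need rescaling or an extended
exponent range. We also do not claim that the computed Sturm count is monotone in the
shift, a property that matters in bisection codes \cite{DemmelDhillonRen}.

The idea behind Lemma \ref{lem:move} is not tied to dimension two, but the
construction \eqref{eq:split} is. Whether linear recurrences of any fixed order can be
evaluated with the same guarantees remains open.

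\end{document}
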